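\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathscr E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sT}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title[Monopoles and mean curvature flow]{Mean curvature flow in codimension three:
Yang--Mills--Higgs approximation and a hidden dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the large mass limit of the gradient flow of the $SU(2)$ Yang--Mills--Higgs
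energy on flat tori of any dimension $n\ge4$. First, we prove that well-prepared solutions
stay smooth and converge, with a rate, to mean curvature flow in codimension three for as long
as the latter is smooth and embedded. Second, we show that the internal phase of the monopoles
acts as an extra space coordinate: if it is not constant, then its graph moves by mean curvature in
dimension $n+1$. Hence, unlike in codimensions one and two, a limit of solutions with bounded
energy can be rectifiable without being a Brakke flow. Both results rest on a stability
estimate for a relative energy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
In codimensions one and two, mean curvature flow (MCF) is the singular limit of gradient flows
from field theory. The energy of solutions to the Allen--Cahn equation converges to a Brakke flow,
by work of Ilmanen~\cite{Ilm} and Soner~\cite{Son}. Bethuel, Orlandi and Smets~\cite{BOS} proved the same for the
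concentrated part of the energy in the Ginzburg--Landau equation, and Parise, Pigati and
Stern~\cite{PPS1} for the self-dual $U(1)$ Higgs flow.

In codimension three, the natural model is the $SU(2)$ Yang--Mills--Higgs energy, whose defects are
magnetic monopoles. Its large mass limit is also central to the program of Donaldson and
Segal~\cite{DS}. The static theory is recent. Parise, Pigati and Stern~\cite{PPS2} proved
$\Gamma$-convergence to the area functional. Badran~\cite{Bad} constructed critical points
which concentrate on prescribed nondegenerate, topologically admissible minimal submanifolds.
To our knowledge, it has been open whether the gradient flow converges to MCF, even for short times.

There are two obstacles. The monotonicity formula of Yang--Mills theory is adapted to codimension
four, see~\cite{HT}, and gives no density bound in codimension three. Moreover, the equation is
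critical for $n=4$ and supercritical for $n\ge5$, where the Yang--Mills flow can blow up~\cite{Nai}.
So it is not even clear that solutions exist for a time independent of the mass.

Our first main result gives existence and convergence up to any time before which the limit flow is
smooth and embedded. It also identifies a more general motion law, which shows that the
codimension-three analogue of the Brakke flow theorems above is false. Our second main result is the
underlying stability estimate, which holds for every smooth solution.

The guiding idea is taken from Hensel and Laux~\cite{HL}. One subtracts from the energy a calibration
term given by the Bogomol'nyi trick, and uses the difference both as a tilt excess and in a Gronwall
argument. This method originates in \cite{FHLS,FLS}; see also Jerrard and Smets~\cite{JS}.
We use several other known ideas. Calibrating the Yang--Mills energy by a differential form is
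classical~\cite{Tian}, and parallel calibrations were used for the flow by Oliveira and Waldron~\cite{OW}.
Our regularity proof follows the scheme of harmonic approximation of De~Giorgi, Allard~\cite{All} and
Brakke~\cite{Bra}, which has elliptic diffuse-interface versions in codimensions one~\cite{Wang} and
two~\cite{DHP}. Finally, the interpretation of the phase of a monopole string as an extra dimension is
familiar in physics, see for instance~\cite{LPS}.

We do not treat curved ambient spaces, Higgs potentials, or times beyond the first singularity of the limit flow.

\subsection{Precise setting and assumptions}
Let $n\ge4$ and $k:=n-3$, and let $M$ be a flat $n$-torus. Balls are taken in the universal cover.
Let $\mathcal V\to M$ be an oriented Euclidean vector bundle of rank three, with the cross product as Lie
bracket. The trivial bundle gives the $SU(2)$ theory, and other bundles give $SO(3)$ theories. For a metric
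connection $A$ and a section $\Phi$, the energy density and the charge form are
\[
e:=\frac\eps2|F_A|^2+\frac1{2\eps}|d_A\Phi|^2,\qquad Z:=\la F_A\wedge d_A\Phi\ra .
\]
The mass is $1/\eps$. We mostly omit the index $\eps$. The gradient flow of $\int_Me$ is
\begin{equation}\label{eq:flow}
\p_tA=-d_A^*F_A-\eps^{-2}[\Phi,d_A\Phi],\qquad \p_t\Phi=-d_A^*d_A\Phi .
\end{equation}

We add a variable $\theta\in\R$ and consider on $M\times\R$ the connection and curvature
\[
\A:=A+\eps^{-1}\Phi\,d\theta,\qquad \F=F_A+\eps^{-1}d_A\Phi\wedge d\theta .
\]
All fields on $M\times\R$ are independent of $\theta$. We identify forms of top degree with functions and
integrate them over $M$. The symbol $\nabla$ denotes the covariant derivative of $\A$, including
$\nabla_\theta=\eps^{-1}[\Phi,\cdot]$, and $\Box:=\p_t-\nabla_\alpha\nabla_\alpha$.
Then $e=\frac\eps2|\F|^2$, and \eqref{eq:flow} is the Yang--Mills flow $\p_t\A=V:=-d_\A^*\F$. Set
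\[
\omega:=\tfrac\eps2\la\F\wedge\F\ra,\qquad
\sT_{\alpha\beta}:=e\,\delta_{\alpha\beta}-\eps\la\iota_\alpha\F,\iota_\beta\F\ra ,
\]
so that $Z=-\iota_{\p_\theta}\omega$. The equation and the Bianchi identity give
\begin{gather}
\label{eq:cons}
d\omega=0,\qquad \p_t\omega=\eps\,d\la V\wedge\F\ra,\qquad
\p_\alpha\sT_{\alpha\beta}=-\eps\la V,\iota_\beta\F\ra,\\
\label{eq:bochner}
\Box\Phi=0,\qquad \Box\F_{\alpha\beta}=2[\F_{\alpha\gamma},\F_{\gamma\beta}].
\end{gather}

The basic solution of the Bogomol'nyi equation $F_A=*d_A\Phi$ on $\R^3$ is the Prasad--Sommerfield
monopole. With $\hat x=x/|x|$, it reads
\begin{equation}\label{eq:PS}
A=(1-\kappa(|x|))[d\hat x,\hat x],\quad \Phi=-\mathfrak h(|x|)\hat x,\qquad
\kappa(r)=\frac r{\sinh r},\quad \mathfrak h(r)=\coth r-\frac1r .
\end{equation}
Its energy (for $\eps=1$) is $4\pi$, its curvature is $O((1+|x|)^{-2})$, and $\Phi$ has a single,
nondegenerate zero. We use the following two known facts from gauge theory.

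\begin{enumerate}
\item[(F1)] Smooth data have a smooth solution of \eqref{eq:flow}, which exists as long as $\F$ stays
bounded. If $|\F|\le R^{-2}$ on $M\times[0,t]$, and initially $|\nabla^j\F|\le C_jR^{-2-j}$ for all $j$,
then $|\nabla^j\F|\le C'_jR^{-2-j}$ on $M\times[0,t]$, with $C_j'$ depending only on $n$ and $C_1,\dots,C_j$.
These are the standard existence theorem and Bernstein estimates for the Yang--Mills flow \cite{DK,Wei}.
\item[(F2)] For a smooth finite-energy solution of $F_A=*d_A\Phi$ on $\R^3$, the function $|\Phi|$ has a limit
$v$ at infinity, and the energy is an integer multiple of $4\pi v$ \cite[Chapter~IV]{JT}. If the energy is
$4\pi v>0$, the solution is \eqref{eq:PS} up to gauge, translation and scaling \cite{Don,AH}. In this case the
$L^2$ solutions of the linearized equation in Coulomb gauge form a space of dimension four \cite{Tau,AH}.
\end{enumerate}

Throughout, we fix $T\in(0,\infty)$ and a geometric evolution with the following property.
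\begin{enumerate}
\item[(A)] $(\Sigma_t)_{t\in[0,T]}$ is a smooth family of closed embedded $k$-dimensional submanifolds of
$M$ with oriented normal bundles, and $\phi_t\colon\Sigma_t\to\R$ is a smooth family of functions whose graphs
move by mean curvature in $M\times\R$.
\end{enumerate}
We call $\phi$ the \emph{phase} and put $v:=(1+|\nabla\phi|^2)^{1/2}$.
The main case is $\phi\equiv0$. Then $v\equiv1$, and (A) says that $\Sigma_t$ is a MCF of codimension three in $M$.
We orient $\Sigma_t$ so that the normal orientation followed by the tangential one is positive.
Constants $C$ may depend on this evolution and on the constants in Definition~\ref{def:prep} below, but not on $\eps$.

Section~\ref{sec:results} contains the main results. Section~\ref{sec:reg} proves existence and convergence,
using the stability estimate. Section~\ref{sec:stab}, which is independent of Section~\ref{sec:reg}, proves that estimate.

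\section{Main results}\label{sec:results}

\subsection{Existence of smooth solutions and convergence to MCF}
We first introduce the relative energy. Let $s:=\dist(\cdot,\Sigma_t)$. Fix $\rho>0$ so small that the
nearest point projection $\pi$ onto the cylinder $\mathcal C_t:=\Sigma_t\times\R$ is smooth on $\{s<2\rho\}$.

The vertical translates of the graph of $\phi_t$ foliate $\mathcal C_t$. At a point of $\mathcal C_t$, let $\Pi$ be the
tangent space of the leaf and $N:=\Pi^\perp$. We orient $N$ by the basis $e_1,\dots,e_4$, where $e_1,e_2,e_3$ is a
positive orthonormal basis of $T^\perp\Sigma_t$ and $e_4:=v^{-1}(\p_\theta-\nabla\phi)$.
Let $\xi_0$ be the unit $k$-form on $\mathcal C_t$ with $\iota_{e_4}\xi_0=0$ and $e^{1234}\wedge\xi_0=1$. Define
\[
\bar\xi:=\frac{\pi^*\xi_0}{|\pi^*\xi_0|},\qquad \xi:=\eta(s)\,\bar\xi ,
\]
where $\eta$ is smooth and nonincreasing, equals $1-s^2$ near $0$, and vanishes for $s\ge\rho$.
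The form $\bar\xi$ is simple. We extend $N$ and $\Pi$ to the tube by $N:=\ker\bar\xi$ and $\Pi:=N^\perp$.
Indices $i,j,l$ refer to orthonormal bases of $N$, and $a,b$ to orthonormal bases of $\Pi$.

Write $\Lambda^2N=\Lambda^+\oplus\Lambda^-$ for the self-dual and anti-self-dual forms. We split
\[
\F=F^++u,\qquad u=F^-+F',\qquad F^\pm\in\Lambda^\pm,\quad F'\perp\Lambda^2N .
\]
The \emph{relative energy} is $\E(t):=\int_Mq$, where $q:=e-\omega\wedge\xi$. Outside the tube $q=e$, and inside
\begin{equation}\label{eq:coercive}
q=\frac\eps2\Big((1-\eta)|F^+|^2+(1+\eta)|F^-|^2+|F'|^2\Big)\simeq\eps|u|^2+s^2e .
\end{equation}
Next, let $\chi$ be a smooth function of $s$ which equals $1$ for $s\le\rho/2$ and $0$ for $s\ge\rho$. For
$p\in\Sigma_t$, let $D_p$ be the oriented normal disc of radius $\rho$. The \emph{charge} at $p$ is
\[
m(p,t):=\int_{D_p}\chi Z .
\]

\begin{definition}\label{def:prep}
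A family of smooth initial data is \emph{well prepared} for $(\Sigma_0,\phi_0)$ if, with constants independent of $\eps$,
\begin{align}
\tag{P1}\label{P1}
&\Phi^{-1}(0)=\Sigma_0, && 0\le1-|\Phi|\le C\eps(\eps+s)^{-1},\\
\tag{P2}\label{P2}
&|\nabla^j\F|\le C_j\eps^{-2-j}\quad(j\ge0), && |[\Phi,\F]|\le C\eps^{-2}\exp(-s/C\eps),\\
\tag{P3}\label{P3}
&q\le C\eps(\eps+s)^{-2}, && |m-4\pi|\le C\eps .
\end{align}
\end{definition}

\begin{theorem}\label{thm:main}
Let $n\ge4$ and assume \textup{(A)}.

\emph{i)} If $\Sigma_0$, with its normal orientation, is the zero set of a transversal section of $\mathcal V$, then
well-prepared data exist.

\emph{ii)} For any well-prepared data and all small $\eps$, the solution of \eqref{eq:flow} is smooth on
$M\times[0,T]$ and satisfies $|\F|\le C\eps^{-2}$ and $\E\le C\eps$. For all $t\in[0,T]$, all functions $\psi$ and all
$k$-forms $\beta$ on $M$ with $C^1$ norm at most one,
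\begin{equation}\label{eq:rate}
\Big|\int_M\psi\,e-4\pi\int_{\Sigma_t}\psi\,v\,d\mathcal H^k\Big|
+\Big|\int_MZ\wedge\beta-4\pi\int_{\Sigma_t}\beta\Big|\le C\sqrt\eps .
\end{equation}
Moreover, the zero set of $\Phi(\cdot,t)$ is a normal graph over $\Sigma_t$ whose $C^1$ norm tends to zero as
$\eps\downarrow0$, uniformly in $t$.
\end{theorem}

The hypothesis in i) cannot be dropped, since the proof of ii) shows that well-prepared Higgs fields vanish transversally.
For the trivial bundle, it says that $\Sigma_0$ is a regular level set of a map $M\to\R^3$.
For $\phi\equiv0$, Theorem~\ref{thm:main} is the convergence to MCF in codimension three.
A nonconstant phase leads to a different motion of the same initial submanifold.

\begin{corollary}
For every $n\ge4$ there are a flat torus $M$, a time $T>0$, and smooth solutions of \eqref{eq:flow} on the trivial
bundle over $M\times[0,T]$, with $|\Phi|\le1$ and uniformly bounded energy, such that the following holds.
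At every time, the energy measures converge to $\mu_t=4\pi v\,\mathcal H^{n-3}\llcorner\Sigma_t$, where $\Sigma_t$ and
$v\ge1$ are smooth, and $Z/4\pi$ converges to $\Sigma_t$ with multiplicity one. Neither $(\mu_t)$ nor
$(\mathcal H^{n-3}\llcorner\Sigma_t)$ is a Brakke flow.
\end{corollary}

\subsection{Stability of the relative energy}
The second result makes no pointwise assumption on the data.

\begin{theorem}\label{thm:stab}
Assume \textup{(A)}. There are a smooth vector field $B$ and a constant $C$, depending only on the geometric evolution,
such that every smooth solution of \eqref{eq:flow} on $[0,T']$, $T'\le T$, satisfies
\begin{equation}\label{eq:stab}
\frac d{dt}\E+\frac\eps2\int_M|V+\iota_B\F|^2\le C\E .
\end{equation}
If $\delta:=\E(0)+\|m(\cdot,0)-4\pi\|_{L^1(\Sigma_0)}\le1$, then $\E\le C\delta$ on $[0,T']$, and the left hand side of
\eqref{eq:rate} is at most $C\sqrt\delta$ on $[0,T']$.
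\end{theorem}

\section{Regularity and convergence}\label{sec:reg}
In this section we prove Theorem~\ref{thm:main} and its corollary, taking Theorem~\ref{thm:stab} for granted.
We first state the intermediate results, then prove them, and finally combine them.

\subsection{Main steps of the proof and intermediate results}

\subsubsection{Initial data}
The data are obtained by placing a monopole of mass $v/\eps$ in each normal disc.

\begin{lemma}\label{lem:data}
Under the hypothesis of Theorem~\ref{thm:main}~i), well-prepared data exist.
\end{lemma}

\subsubsection{The bootstrap hypothesis}
For well-prepared data, Theorem~\ref{thm:stab} gives $\E\le C\eps$ and \eqref{eq:rate} while the solution is smooth.
This does not exclude singularities, because the natural unit of energy in a ball of radius $\eps$ is only $\eps^k$.
We have to show that the relative energy does not concentrate. Put
\[
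\sigma:=\frac1{8n^2},\qquad r_0:=\eps^{2n\sigma}=\eps^{1/(4n)},\qquad
\ell:=\eps|\log\eps|^2,\qquad r_1:=\eps|\log\eps|^3 .
\]
In Lemmas~\ref{lem:density}--\ref{lem:far} and Proposition~\ref{prop:decay}, we assume that the data are well prepared,
that the solution is smooth on $[0,T_*]$ for some $T_*\le T$, and that
\begin{equation}\tag{H}\label{H}
X(r):=\sup_{z\in M,\ 0\le t\le T_*}\ r^{-k}\int_{B_r(z)}q(\cdot,t)\le\eps^\sigma
\qquad\text{for all }0<r\le r_0 .
\end{equation}
All times lie in $[0,T_*]$, and $\eps$ is small. The symbol $o(1)$ refers to $\eps\downarrow0$ and is uniform in $T_*$,
in the base points and in the radii. We may therefore argue along sequences, and we pass to subsequences without comment.
By $O(\eps^\infty)$ we mean $O(\eps^j)$ for every $j$.

\subsubsection{Freezing the calibration}
Given a base point $(z_0,t_0)$, choose a nearest point $p\in\Sigma_{t_0}$ and put $s_0:=s(z_0,t_0)$.
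In the local arguments, $\bar\xi,\Pi,N,e_i,v$ denote their \emph{constant} values at $(p,t_0)$, and the
splitting $\F=F^++u$ refers to these values. The density $q$ keeps its meaning. We use coordinates
$z=z_0+(y,x)$ with $y\in T_p\Sigma_{t_0}$ and $x\in T_p^\perp\Sigma_{t_0}=\R^3$.

If $|z-z_0|\le\Lambda r$ and $|t-t_0|\le\Lambda r^2$, then \eqref{eq:coercive} and the smoothness of $\bar\xi$ give,
with $C$ depending on $\Lambda$,
\begin{equation}\label{eq:compare}
\eps|u|^2+s_0^2e\le C(q+r^2e),\qquad q\le C(\eps|u|^2+s_0^2e+r^2e).
\end{equation}
Since $\omega=e\,e^{1234}+O(\eps|\F||u|)$ and $e_4\cdot\p_\theta=1/v$, we also have
\begin{equation}\label{eq:Z}
vZ=e\,dx^{123}+O(\eps|\F||u|).
\end{equation}
Let $\cQ\F:=\F-*(\F\wedge\bar\xi)=2F^-+F'=\cQ u$ and $Q:=\frac\eps2\la\cQ\F,\F\ra\simeq\eps|u|^2$.
As $\bar\xi$ is constant, the Bianchi identity yields
\begin{equation}\label{eq:VQ}
V=-d_\A^*\cQ u .
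\end{equation}
Using $\p_t\F=d_\A V$ and integrating by parts, we get for every spatial cutoff $\zeta$
\begin{equation}\label{eq:local}
\frac d{dt}\int\zeta^2Q+\frac\eps2\int\zeta^2|V|^2\le C\int|\nabla\zeta|^2Q .
\end{equation}
The same inequality holds with $e$ in place of $Q$.

\subsubsection{The structure of the solution}
The closedness of $Z$ replaces the missing monotonicity formula.

\begin{lemma}\label{lem:density}
We have $\int_{B_r(z)}e\le Cr^k$ for all $z$, $t$ and $\eps^2\le r\le1$.
For any sequence of base points and radii $\eps\le r\le r_0$, the measures $r^3e(z_0+r(y,x),t_0)\,dy\,dx$
converge along a subsequence to $dy\otimes\nu$, where $\nu$ is a measure on $\R^3$ with $\nu(\R^3)\le4\pi v$.
The limit is the same if the time $t_0$ is replaced by $t_0+O(r^2)$.
\end{lemma}

In statements about limits, $v$ stands for the limit of the frozen values.
Let $\Gamma_t:=\{\Phi(\cdot,t)=0\}$ and $\varrho:=\dist(\cdot,\Gamma_t)$.

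\begin{lemma}\label{lem:micro}
\emph{a)} $|\nabla^j\F|\le C_j\eps^{-2-j}$ for all $j\ge0$.

\emph{b)} After rescaling by $\eps$ around points $z_0\in\Gamma_{t_0}$, the fields converge locally smoothly, up to gauge,
to a limit with $u=0$. On each slice $\{y\}\times\R^3$, the pair $(A,v\Phi)$ of the limit is the Prasad--Sommerfield
monopole of mass $v$ centered at $x=0$.

\emph{c)} $\Gamma_t$ is a normal graph over $\Sigma_t$ with $C^1$ norm $o(1)$, and its normal speed is $o(1/\eps)$.

\emph{d)} For every $\delta>0$ there is $L$ such that, for small $\eps$, we have $|\Phi|\ge\frac12$ and
$\eps^2|\F|+\eps^3|\nabla\F|\le\delta$ on $\{\varrho\ge L\eps\}$.
\end{lemma}

Away from the zero set, the curvature is abelian and solves the heat equation, up to negligible errors.

\begin{lemma}\label{lem:far}
\emph{a)} $|[\Phi,\F]|\le C\eps^{-2}\exp(-\varrho/C\eps)$. On $\{\varrho\ge\ell/2\}$, with $\hat\Phi:=\Phi/|\Phi|$,
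\[
\F-\la\F,\hat\Phi\ra\hat\Phi=O(\eps^\infty),\qquad(\p_t-\Delta)\la\F,\hat\Phi\ra=O(\eps^\infty).
\]

\emph{b)} Let $z_0\in\Gamma_{t_0}$ and $\ell\le r\le r_0$. Then $\nu=4\pi v\delta_0$ in Lemma~\ref{lem:density}.
For fixed $\Lambda$, in the region $|y|,|x|\le\Lambda r$, $|t-t_0|\le\Lambda r^2$, the zero set is a graph $x=h(y,t)$ with
$|\nabla_yh|=o(1)$ and $|h|=o(r)$.

\emph{c)} If $\ell\le R\le\min\{r_0,\varrho(z,t),\sqrt t\}$ and $\mathsf P$ is a constant orthogonal projection of
$\Lambda^2\R^{n+1}$, then
\[
|\mathsf P\F(z,t)|^2\le CR^{-n}\sup_{t-R^2\le t'\le t}\int_{B_R(z)}|\mathsf P\F(\cdot,t')|^2+O(\eps^\infty).
\]
\end{lemma}

\subsubsection{Non-concentration of the relative energy}
The central step is the next proposition. To leading order, $u$ consists of a caloric field in the bulk and of the four zero
modes of the monopole. The amplitudes of the zero modes are the tilt of the graph in $M\times\R$, and they solve the
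heat equation in $k$ variables.

\begin{proposition}\label{prop:decay}
There is a constant $C_0$ such that, for every $\vartheta\in(0,\frac14)$ and all $\eps\le\eps_0(\vartheta)$,
\[
X(\vartheta r)\le C_0\big(X(r)+r_0\big)\qquad\text{for all }r_1\le r\le r_0 .
\]
\end{proposition}

It is essential that $C_0$ does not depend on $\vartheta$.

\subsection{Proofs for intermediate results}

\begin{proof}[Proof of Lemma~\ref{lem:data}]
By Taylor's formula, the given section has the form $p+x\mapsto L(p,x)x$ near $\Sigma_0$, with $L$ invertible and
orientation preserving. So in a small tube we may identify $\mathcal V$ with $\pi^*T^\perp\Sigma_0$ and the section with $x$.
We may take this identification to be isometric, since any two fiber metrics differ by an automorphism.
Let $\mathbf n$ be the normalized section on $M\setminus\Sigma_0$. Let $\nabla^0$ be a metric connection which
equals the pulled-back normal connection in the tube. Extend $v$ and $\phi_0$ smoothly to $M$, constant on the normal discs
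of the tube. Let $0\le\chi_1\le1$ be a cutoff supported in the tube and equal to $1$ near $\Sigma_0$. Set
\begin{gather*}
A':=\nabla^0+\big(1-\chi_1\kappa(vs/\eps)\big)[\nabla^0\mathbf n,\mathbf n],\qquad
\Phi:=-\big(1-\chi_1+\chi_1\mathfrak h(vs/\eps)\big)\mathbf n,\\
A:=A'-\eps^{-1}\Phi\,d\phi_0 .
\end{gather*}
These fields are smooth at scale $\eps$, because $(1-\kappa(r))/r^2$ and $\mathfrak h(r)/r$ are smooth and even.
This gives \eqref{P1} and the first part of \eqref{P2}. We have
\[
\F=F_{A'}+\eps^{-1}d_{A'}\Phi\wedge d(\theta-\phi_0).
\]
The connection $\nabla^0+[\nabla^0\mathbf n,\mathbf n]$ makes $\mathbf n$ parallel, and $\kappa$ decays exponentially.
This gives the second part of \eqref{P2}, and $|\F|\le C$ where $\chi_1\ne1$.

Where $\chi_1=1$, we compute on the disc over $p$, in a normal frame which is parallel at $p$. The derivatives in $x$
give the curvature of the monopole of mass $v/\eps$. The curvature of the normal connection contributes $O(1)$.
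The derivatives of $v$ contribute $O((\eps+s)^{-1})$, since $|\kappa'(r)|+r|\mathfrak h'(r)|\le C/(1+r)$.
Also $d(\theta-\phi_0)=ve^4(p)+O(s)$. Hence $\F$ is the sum of a form in $\Lambda^+(p)$ of size $O((\eps+s)^{-2})$
and an error $O((\eps+s)^{-1})$. By \eqref{eq:coercive}, $q\le C\eps(\eps+s)^{-2}$. Finally, near $p$ the restriction of $Z$
to $D_p$ is the charge density of the monopole, and elsewhere it is $O(\eps)$. So $m=4\pi+O(\eps)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:density}]
Since $\sqrt\eps\,r_0^{-k-1}\to0$, the density bound for $r\ge r_0$ follows from \eqref{eq:rate}.
Let $D_*<\infty$ be the supremum of $r^{-k}\int_{B_r(z)}e$ over all $z$, $t$ and $\eps^2\le r\le r_0$.

Fix $0\le\varphi\in C_c^\infty(B_1^k)$ with integral one and positive on $\overline{B^k_{1/2}}$. Fix a radially nonincreasing
$\chi_0\in C_c^\infty(B_1^3)$ which equals $1$ on $B_{1/2}^3$. At time $t_0$, put
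\[
\Theta(r):=r^{-k}\int\varphi(y/r)\,\chi_0(x/r)\,e .
\]
For $r_0\le r\le\sqrt{r_0}$, the part of $\Sigma_{t_0}$ in the support of the integrand is contained in a graph over the $y$-plane
with slope $o(1)$. So \eqref{eq:rate} gives $\Theta(r)\le4\pi v+o(1)$ for these radii.

Let $\eps^2\le r\le2r_0$ and $g(y):=\int\chi_0(x/r)Z_{123}\,dx$. From $dZ=0$ and \eqref{eq:Z},
\begin{equation}\label{eq:gradg}
r|\nabla g(y)|\le C\int_{r/2\le|x|\le r}\eps|\F||u|\,dx .
\end{equation}
By \eqref{H}, \eqref{eq:compare} and a covering, $r^{-k}\int_{B_{2r}(z_0)}\eps|\F||u|\le C\eps^{\sigma/2}(1+D_*)$.
Up to errors of this size we may replace $e$ by $vZ_{123}$ in $\Theta(r)$. By \eqref{eq:gradg} and the Poincar\'e inequality in $L^1$,
we may also replace $r^{-k}\varphi(y/r)$ by $(r/2)^{-k}\varphi(2y/r)$. As $\chi_0(2x/r)\le\chi_0(x/r)$, we obtain
\[
\Theta(r/2)\le\Theta(r)+C\eps^{\sigma/2}(1+D_*).
\]
Summing over at most $C|\log\eps|$ dyadic scales gives
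\[
\Theta(r)\le4\pi v+o(1)(1+D_*)\qquad\text{for }\eps^2\le r\le\sqrt{r_0}.
\]
Since $r^{-k}\int_{B_r(z_0)}e\le C\Theta(2r)$, it follows that $D_*\le C$.

Now rescale by $r$. By \eqref{eq:Z}, the densities $e$ and $vZ_{123}$ have the same limit, and the other components of $Z$
tend to zero. So the limit is independent of $y$, because $dZ=0$. The bound on $\Theta(\Lambda r)$ for each fixed
$\Lambda$ gives $\nu(\R^3)\le4\pi v$. Finally, \eqref{eq:local} shows that $r^{-k}\iint\eps|V|^2\le C\eps^\sigma$ on parabolic cylinders of
size comparable to $r$. By \eqref{eq:cons}, $\p_tZ$ is the exterior derivative of a form of size $O(\eps|V||\F|)$.
Hence the limit does not depend on time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:micro}]
Let $K$ be a large constant, and suppose that $|\F|$ reaches the value $K\eps^{-2}$ for the first time at $(z,t)$.
By (F1), $|\F(\cdot,t)|\ge K\eps^{-2}/2$ on $B_r(z)$ with $r=c\eps K^{-1/2}$, where $c$ does not depend on $K$.
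Then $r^{-k}\int_{B_r(z)}e\ge c'K^{1/2}$, which contradicts Lemma~\ref{lem:density} if $K$ is large. Now a) follows from (F1).

The function $w:=1-|\Phi|^2$ satisfies $0\le(\p_t-\Delta)w=2|d_A\Phi|^2\le4\eps e$. In particular $w\ge0$.
By Lemma~\ref{lem:density}, the heat semigroup $P_{t'}$ satisfies $P_{t'}e\le C(t')^{-3/2}$ for $\eps^2\le t'\le T+1$.
Duhamel's formula and \eqref{P1} then give, for $\eps\le R\le1$,
\begin{equation}\label{eq:w}
R^{-n}\int_{B_R(z)}w\le C\,P_{R^2}w(z)\le C\eps/R .
\end{equation}

Rescale by $\eps$ around any sequence of base points. By a), the fields converge locally smoothly in radial gauge.
By \eqref{H} and \eqref{eq:compare}, the limit $(A,\Phi)$ has $u=0$. Put $c:=\nabla\phi(p)$ and $A':=A+\Phi\,c\cdot dy$.
Then $\A=A'+v\Phi\,e^4$. The vanishing of $F'$ says that $d_{A'}\Phi$ and $F_{A'}$ have no $dy$ components, so
$(A',\Phi)$ is gauge equivalent to a pair on $\R^3$. The vanishing of $F^-$ says that $F_{A'}=*d_{A'}(v\Phi)$.
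The energy of this pair is at most $4\pi v$ by Lemma~\ref{lem:density}, and $|v\Phi|\to v$ at infinity by (F2) and \eqref{eq:w}.
By (F2), the limit is either flat with $|\Phi|\equiv1$, or a translate of the monopole of mass $v$.
This proves b). It also proves d), because the nondegenerate zeros of the limit persist along the sequence.

By b), $\Gamma_t$ is cut out transversally, and its tangent plane at $z_0$ is $o(1)$-close to $T_p\Sigma_t$.
Also $\int_{B_\eps(z_0)}e\ge c\eps^k$, so $s_0=o(1)$ by \eqref{H} and \eqref{eq:compare}.Hence $\pi\colon\Gamma_t\to\Sigma_t$ is a local diffeomorphism, and the number of preimages is locally constant in space and time.
It equals one at $t=0$, so $\Gamma_t$ is a normal graph. By \eqref{eq:VQ} we have $\eps^3|V|=o(1)$. Thus
$\eps^2|\p_t\Phi|=o(1)$, which gives the bound on the speed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
a) Let $\Psi:=[\Phi,\F]$. We work on the set $\{\varrho\ge L\eps\}$ of Lemma~\ref{lem:micro}~d). By \eqref{eq:bochner},
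\[
\Box\Psi=[\Phi,\Box\F]-2[\nabla_\alpha\Phi,\nabla_\alpha\F].
\]
The first term is $O(|\F||\Psi|)$ by the Jacobi identity. For the second, we use that
$|[a,b]|\le C(|a||[\Phi,b]|+|b||[\Phi,a]|)$ for $|\Phi|\ge\frac12$, together with
\[
|\nabla\Phi|\le\eps|\F|,\qquad|[\Phi,\nabla\Phi]|\le\eps|\Psi|,\qquad
|[\Phi,\nabla\F]|\le|\nabla\Psi|+C\eps|\F||\Psi| .
\]
This gives $|\Box\Psi|\le C\delta(\eps^{-2}|\Psi|+\eps^{-1}|\nabla\Psi|)$. As $\Psi\perp\Phi$, we have
$|\nabla\Psi|\ge|\nabla_\theta\Psi|\ge|\Psi|/2\eps$. For a fixed small $\delta$ we conclude that
\[
(\p_t-\Delta)|\Psi|^2\le-\tfrac14\eps^{-2}|\Psi|^2\qquad\text{on }\{\varrho\ge L\eps\}.
\]
Let $R:=\varrho(z,t)\ge4L\eps$. By the bound on the speed, $\varrho\ge R/4$ at all $(z',t')$ with
$\max_j|z_j'-z_j|\le R/(2\sqrt n)$ and $\max\{0,t-\eps R\}\le t'\le t$. On this set we compare $|\Psi|^2$ with
\[
C\eps^{-4}\bigg(\exp\Big(-\frac{cR}\eps\Big)\sum_{j=1}^n\cosh\frac{z_j'-z_j}{2\eps}
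+\exp\Big(-\frac{t'-t+\eps R}{4\eps^2}\Big)\bigg).
\]
For small $c>0$, this function dominates $|\Psi|^2$ on the parabolic boundary, by Lemma~\ref{lem:micro}~a) and \eqref{P2}.
The maximum principle yields the exponential decay.

On $\{\varrho\ge L\eps\}$ we have $|\nabla\hat\Phi|\le C\eps|\Psi|$, $|\Box\hat\Phi|\le C\eps^{-2}$ and
$\la\Box\hat\Phi,\hat\Phi\ra=|\nabla\hat\Phi|^2$. So \eqref{eq:bochner} gives
$|(\p_t-\Delta)\la\F,\hat\Phi\ra|\le C\eps^{-2}|\Psi|$. The remaining claims follow from the definition of $\ell$.

b) The graph property and the slope bound follow from Lemma~\ref{lem:micro}~c). By Lemma~\ref{lem:micro}~b), each slice
carries energy at least $4\pi v-C/L-o(1)$ in $\{|x-h|<L\eps\}$. Hence $\nu\ge4\pi v\delta_0$, and equality holds by
Lemma~\ref{lem:density}. If $|h|=o(r)$ failed, then by continuity there would be a fixed $\gamma>0$ and times
$t=t_0+O(r^2)$ with $|h(0,t)|=\gamma r$. Then $\nu$ would have a second atom, which is impossible.

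c) There is no zero in $B_{3R/4}(z)\times[t-R^2,t]$. Indeed, by b), such a zero would be within distance $o(R)$ of $\Gamma_t$.
So a) applies on $B_{R/4}(z)\times[t-R^2,t]$, and the claim is the interior estimate for the heat equation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Fix $\vartheta$. Consider any sequences $\eps\downarrow0$, $r\in[r_1,r_0]$ and $(z_1,t_0)$, and put $\tau^2:=X(r)+r_0$.
It suffices to show that, along a subsequence,
\begin{equation}\label{eq:goal}
\limsup\ \tau^{-2}(\vartheta r)^{-k}\int_{B_{\vartheta r}(z_1)}q(\cdot,t_0)\le C,
\end{equation}
with $C$ independent of $\vartheta$ and of the sequences.

\smallskip
\emph{Step 1: Two easy cases.}
Suppose that $t_0/r^2$ stays bounded. Let $R:=\vartheta r$ and $X_R(t):=\sup_zR^{-k}\int_{B_R(z)}q(\cdot,t)$.
By \eqref{P3}, $X_R(0)\le C\eps$. We apply \eqref{eq:local} to $Q+s_0^2e$ and use \eqref{eq:compare}, Lemma~\ref{lem:density}
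and a covering. For $t\le t_0$ this gives
\[
X_R(t)\le C'(\eps+R^2)+C'R^{-2}\int_0^t\big(X_R(t')+R^2\big)\,dt',
\]
where $C'$ may depend on $\sup t_0/R^2$. By Gronwall's lemma, $X_R(t_0)=O(\eps+r_0^2)=o(\tau^2)$.

From now on $t_0/r^2\to\infty$. Suppose that $\varrho(z_1,t_0)\ge r$. We freeze at $(z_1,t_0)$ and apply Lemma~\ref{lem:far}~c)
to $u$ and to $\F$. With \eqref{eq:compare} this gives $q(\cdot,t_0)\le Cr^{-3}\tau^2$ on $B_{r/2}(z_1)$, which implies \eqref{eq:goal}.

In the remaining case we take as base point a zero $z_0\in\Gamma_{t_0}\cap B_r(z_1)$. By Lemma~\ref{lem:far}~b) we have
$\int_{B_r(z_0)}e\ge cr^k$, so \eqref{eq:compare} gives $s_0^2\le C\tau^2$. In view of \eqref{eq:compare} and the density bound,
it remains to prove \eqref{eq:goal} with $\eps|u|^2$ in place of $q$.

\smallskip
\emph{Step 2: Rescaling and bounds on slices.}
We rescale parabolically by $r$ around $(z_0,t_0)$ and keep the notation. The new fields solve \eqref{eq:flow} with
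parameter $\lambda:=\eps/r\to0$. Put
\[
U:=\frac{\sqrt\lambda}\tau\,u,\qquad Y:=\frac{\sqrt\lambda}\tau\,V,\qquad G:=\sqrt\lambda\,F^+ .
\]
The estimates below hold on every fixed cylinder $\{|y|,|x|<\Lambda,\ -\Lambda<t\le0\}$, with constants depending on $\Lambda$.
Only finitely many fixed values of $\Lambda$ are needed. We write $\zeta$ for a space-time cutoff which equals $1$ on the cylinder at hand.
By \eqref{eq:compare} and \eqref{eq:local},
\[
\|U\|_{L^2}+\|Y\|_{L^2}\le C .
\]
Let $\|\cdot\|_x$ be the $L^2$ norm on a slice $\{|x|<\Lambda\}$. We claim that, uniformly in $(y,t)$ and for fixed $L$,
\begin{equation}\label{eq:slices}
\lambda^2\|u\|_\infty+\tau\|U\|_x=o(1),\qquad\|G\|_x\le C,\qquad
\|G\mathbf 1_{\{|x-h|>L\lambda\}}\|_x^2\le\frac CL+o(1).
\end{equation}

Indeed, \eqref{H} and \eqref{eq:compare} give $R^{-k}\int_{B_R}\lambda|u|^2\le C\eps^\sigma$ for $\lambda\le R\le1$.
Interpolating the case $R=\lambda$ with $|\nabla u|\le C\lambda^{-3}$ gives $\lambda^2|u|\le C\eps^{\sigma/(n+2)}$.
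Where $|x-h|\ge2\lambda|\log\eps|^2$, Lemma~\ref{lem:far}~c) gives
\[
\lambda|u|^2\le C\eps^\sigma|x-h|^{-3},\qquad e\le C|x-h|^{-3}.
\]
Integrating the two bounds for $u$ over a slice loses only powers of $|\log\eps|$. So $\tau\|U\|_x=o(1)$.
Next, consider $g=\int\chi_0(x/2\Lambda)Z_{123}\,dx$. By \eqref{eq:gradg} and the last display, $\nabla_yg\to0$ uniformly.
The averages of $g$ in $y$ tend to $4\pi$, uniformly in $t$, by Lemmas~\ref{lem:density} and~\ref{lem:far}~b).
Hence $g\to4\pi$ uniformly, and by \eqref{eq:Z} every slice has energy at most $4\pi v+o(1)$.
All but $C/L+o(1)$ of it lies in $\{|x-h|<L\lambda\}$, by Lemma~\ref{lem:micro}~b). This proves \eqref{eq:slices}.

\smallskip
\emph{Step 3: The core.}
Let $U_a:=(U_{ai})_{i=1}^4$, viewed as a one-form on $N$. Let $U^\circ$ be the part of $U$ in $\Lambda^-\oplus\Lambda^2\Pi$.
In $\mathfrak{so}(n+1)$, the space $\Lambda^+$ is a subalgebra which commutes with $\Lambda^-\oplus\Lambda^2\Pi$. So \eqref{eq:bochner} gives
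\begin{equation}\label{eq:boxU}
\Box U^\circ=O(|u||U|),\qquad\Box U_{ai}=2[F^+_{ij},U_{aj}]+O(|u||U|).
\end{equation}
For a one-form $b$ on $N$, put $Db:=(\sqrt2\,(d_Nb)^-,d_N^*b)$, where $d_N$ uses only the derivatives $\nabla_1,\dots,\nabla_4$.
Integration by parts over $\R^n$ gives, for compactly supported $b$, the Weitzenb\"ock formula
\[
\int|Db|^2=\int\sum_i|\nabla_ib|^2-2\la b_i,[F_{ij}^+,b_j]\ra .
\]
We test \eqref{eq:boxU} with $\zeta^2U$ and use \eqref{eq:slices}:
\begin{equation}\label{eq:coreenergy}
\lambda^2\iint|\nabla(\zeta U^\circ)|^2+\sum_{a,b}|\nabla_b(\zeta U_a)|^2+\sum_a|D(\zeta U_a)|^2
\le C\lambda^2(1+\|u\|_\infty)\to0 .
\end{equation}
Kato's and Hardy's inequalities on the slices now give, for each fixed $L$,
\begin{equation}\label{eq:Ucirc}
\|U^\circ\mathbf 1_{\{|x-h|<L\lambda\}}\|_{L^2}\to0 .
\end{equation}
Let $D'$ be the operator on slices obtained from $D$ by replacing $\nabla_4$ with $v\lambda^{-1}[\Phi,\cdot]$.
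Since $e_4-v\p_\theta\in\Pi$, \eqref{eq:coreenergy} also gives $\lambda\|D'U_a\|_{L^2}\to0$.

For a one-form $b$ on a slice, define $J^i(b):=\int\chi_0(x)\la b,\iota_iG\ra\,dx$. We claim that for all $L$ and $\delta>0$ there is
$C_{L,\delta}$ such that, for small $\eps$, on every slice and for every $b$,
\begin{equation}\label{eq:modes}
\Big\|\Big(b-\frac1{4\pi v}\sum_iJ^i(b)\,\iota_iG\Big)\mathbf 1_{\{|x-h|<L\lambda\}}\Big\|_x
\le\delta\|b\|_x+C_{L,\delta}\,\lambda\|D'b\|_x .
\end{equation}
Otherwise there is a sequence with $\|b\|_x=1$ and $\lambda\|D'b\|_x\to0$ for which the left hand side exceeds $\delta$.
Rescale the slices by $\lambda$ around $x=h$, preserving $L^2$ norms. By Lemma~\ref{lem:micro}~b), $\lambda D'$ converges to
the gauge-fixed linearized Bogomol'nyi operator of the monopole. This operator is elliptic. So $b$ converges weakly in $L^2(\R^3)$, and strongly
in $L^2_{\rm loc}$, to an element of its kernel. By \eqref{eq:slices}, $\chi_0G$ converges strongly in $L^2(\R^3)$ to the
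self-dual curvature $G_\infty$ of the monopole. The four forms $\iota_iG_\infty$ lie in the kernel, since
$d_N\iota_iG_\infty=\nabla_iG_\infty$ and $d_N^*G_\infty=0$. By self-duality, they are orthogonal with squared norm
$\frac12\|G_\infty\|_{L^2}^2=4\pi v$. By (F2) they span the kernel. Hence the left hand side of \eqref{eq:modes} tends to zero, a contradiction.

Put $J_a^i:=J^i(U_a)$, $J:=(J_a^i)$ and $J_0^i:=J^i(Y)$. These functions of $(y,t)$ are bounded in $L^2$.
From \eqref{eq:Ucirc} and \eqref{eq:modes} we obtain, with $C$ independent of $L$,
\begin{equation}\label{eq:core}
\int_{|x-h|<L\lambda}|U|^2\,dx\le C|J|^2+(\text{a term tending to zero in }L^1(dy\,dt)).
\end{equation}

\smallskip
\emph{Step 4: The tilt $J$ converges strongly to a caloric function.}
We write $\mathsf o$ for any function of $(y,t)$ which tends to zero in $L^2$. By \eqref{eq:slices}, \eqref{eq:Ucirc} and $h\to0$,
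the slice integrals of
\begin{equation}\label{eq:negligible}
|G||U^\circ|,\qquad\tau|U|(|U|+|Y|),\qquad|x||G|(|U|+|Y|)
\end{equation}
are all $\mathsf o$. Note that $|\nabla\chi_0|\le C|x|$. On functions of $y$, the derivatives $\p_a$ form a basis of the
constant-coefficient derivatives, and $\p_4$ is a linear combination of them.

Self-duality gives $\la\iota_iG,\iota_jG\ra=\frac12|G|^2\delta_{ij}$. Therefore
\[
\tau^{-1}\sT_{ai}=-\la U_a,\iota_iG\ra+O(\tau|U|^2),\qquad
\tau^{-1}\sT_{ij}=O(|G||U^\circ|+\tau|U|^2).
\]
We integrate the last identity of \eqref{eq:cons}, with $\beta=i$, against $\tau^{-1}\chi_0(x)\,dx$. This yields
\begin{equation}\label{eq:div}
\sum_a\p_aJ_a^i=J_0^i+\mathsf o+\p_y\mathsf o .
\end{equation}

The other two identities of \eqref{eq:cons} say that the space-time form $\Omega:=\tau^{-1}(\omega+\lambda\,dt\wedge\la V\wedge\F\ra)$
is closed. Let the index $0$ stand for time, and let $\hat\imath$ be the triple $\{1,2,3,4\}\setminus\{i\}$, ordered so that
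$e^i\wedge e^{\hat\imath}=e^{1234}$. Since $e^i\wedge\la b\wedge G\ra=\la b,\iota_iG\ra e^{1234}$ for one-forms $b$ on $N$,
\[
\int\chi_0\,\Omega_{a\hat\imath}\,dx=J_a^i+\mathsf o,\qquad\int\chi_0\,\Omega_{0\hat\imath}\,dx=J_0^i+\mathsf o .
\]
Moreover, $\Omega_{abjl}=O(|G||U^\circ|+\tau|U|^2)$ and $\Omega_{0ajl}=O(|Y|(|G|+\tau|U|))$.
We integrate the components $(a,b,\hat\imath)$ and $(0,a,\hat\imath)$ of $d\Omega=0$ against $\chi_0\,dx$:
\begin{align}
\label{eq:curl}
\p_aJ_b^i-\p_bJ_a^i&=\mathsf o+\p_y\mathsf o,\\
\label{eq:time}
\p_t(J_a^i+\mathsf o)-\p_a(J_0^i+\mathsf o)&=\mathsf o+\p_4K_a^i .
\end{align}
Here $K_a^4=0$, and $K_a^i=\pm\int\chi_0\,\Omega_{0ajl}\,dx$ for $\{i,j,l\}=\{1,2,3\}$. These terms are bounded in $L^2$.
Integrating the component $(0,a,1,2,3)$ of $d\Omega=0$ against $x_i\chi_0\,dx$ and using \eqref{eq:negligible}, we find
$K_a^i=\mathsf o+\p_t\mathsf o+\p_y\mathsf o$. So $K_a^i\rightharpoonup0$.

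Multiply by a cutoff in $y$ and take the Fourier transform in $y$. Then \eqref{eq:div} and \eqref{eq:curl} show that $J$ is locally
the sum of a sequence bounded in $L^2_tH^1_y$ and a term $\mathsf o$. Thus the mollification of $J$ in $y$ at scale $\gamma$ differs from $J$ by
$C\gamma+o(1)$ in $L^2$. For fixed $\gamma$, these mollifications are precompact in $L^2$ by \eqref{eq:time}.
Hence $J\to J^\infty$ strongly in $L^2$. Passing to the limit in \eqref{eq:div}--\eqref{eq:time}, we get
\[
\p_tJ_a^\infty=\sum_b\p_a\p_bJ_b^\infty=\sum_b\p_b\p_bJ_a^\infty .
\]
By the interior estimate for the heat equation, $|J^\infty|\le C$ on $\{|y|<2,\ -1<t<0\}$.

\smallskip
\emph{Step 5: An elliptic system for $u$.}
Let $\mathcal W:=(\Pi\wedge\Lambda^+)\oplus\Lambda^3N$, and let $\mathsf P$ be the projection of $\Lambda^3\R^{n+1}$ onto $\mathcal W^\perp$.
As $d_\A F^+$ takes values in $\mathcal W$, the Bianchi identity and \eqref{eq:VQ} give
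\begin{equation}\label{eq:system}
d_\A^*\cQ U=-Y,\qquad\mathsf P\,d_\A U=0 .
\end{equation}
We claim that the constant-coefficient operator $\mathcal Df:=(d^*\cQ f,\mathsf P\,df)$, acting on real two-forms $f\perp\Lambda^+$,
has injective symbol.

Let $\mathsf k\ne0$ be a covector with $N$-component $\mathsf k_N$, and assume $\iota_{\mathsf k}\cQ f=0$ and $\mathsf k\wedge f\in\mathcal W$.
We first find $f^+\in\Lambda^+$ with $\mathsf k\wedge(f+f^+)=0$. If $\mathsf k_N=0$, then $\mathsf k\wedge f\perp\mathcal W$, and $f^+=0$ works.
If $\mathsf k_N\ne0$, then $\mathsf k_N\wedge\cdot$ is injective on $\Lambda^+$, and its image is the three-dimensional space
$\mathsf k_N\wedge\Lambda^2N$. So we can choose $f^+$ such that $\mathsf k\wedge(f+f^+)$ has no component in $\Lambda^3N$. Then
$\mathsf k\wedge(f+f^+)=\sum_ae^a\wedge w_a$ with $w_a\in\Lambda^+$. Wedging with $\mathsf k$ gives $\mathsf k_N\wedge w_a=0$, hence $w_a=0$.
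In both cases $f+f^+=\mathsf k\wedge b$ for a one-form $b$, and
\[
\la\cQ f,f\ra=\la\cQ f,\mathsf k\wedge b\ra=\la\iota_{\mathsf k}\cQ f,b\ra=0 .
\]
So $f=0$, as claimed. Consequently, compactly supported $f$ on $\R^n$ satisfy $f=\mathcal K*\mathcal Df$, where the kernel $\mathcal K$ is
smooth away from the origin and homogeneous of degree $1-n$.

\smallskip
\emph{Step 6: The region outside the core.}
By \eqref{eq:boxU}, $|\Box U|\le C|\F||U|$. We test this with $\zeta^2\zeta_1^2U$, where $\zeta_1$ is a function of $|x-h|/(L\lambda)$
which vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. By Lemma~\ref{lem:micro}~c),
$\lambda^2(|\nabla\zeta_1|^2+|\p_t\zeta_1|)\le C/L$. By Lemma~\ref{lem:micro}~d), $\lambda^2|\F|$ is small on the support of $\zeta_1$ when $L$ is large.
Since $|[\Phi,U]|\le\lambda|\nabla U|$, we obtain
\begin{equation}\label{eq:transverse}
\lim_{L\to\infty}\limsup_{\eps\downarrow0}\|[\Phi,U]\mathbf 1_{\{|x-h|>L\lambda\}}\|_{L^2}=0 .
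\end{equation}

It remains to control $f:=\la U,\mathbf n\ra$, where now $\mathbf n:=\Phi/\max\{|\Phi|,\frac12\}$. By Lemmas~\ref{lem:micro} and~\ref{lem:far}~a),
$|\nabla\mathbf n|\le C\lambda^{-1}\exp(-|x-h|/C\lambda)$. By \eqref{eq:system}, $\mathcal D(\zeta f)$ is the sum of a term bounded in $L^2$
and a term of size $O(|\nabla\mathbf n||\zeta U|)$. Convolving with $\mathcal K$, we get a corresponding splitting $\zeta f=f_1+f_2$,
where $f_1$ is bounded in $L^2_tH^1_{\rm loc}$.

To estimate $f_2$, fix $t$, extend $h$ to a Lipschitz function on $\R^k$, and use the bi-Lipschitz change of variables $x\mapsto x-h(y)$.
Since $\int_{\R^k}(|y|+|x|)^{1-n}dy=C|x|^{-2}$, Young's inequality in $y$ gives
\[
\|f_2(\cdot,x)\|_{L^2_y}\le C\int_{\R^3}\frac{S(x')}{|x-x'|^2}\,dx',\qquad
S(x'):=\frac1\lambda\exp\Big(-\frac{|x'|}{C\lambda}\Big)\|\zeta U(\cdot,x')\|_{L^2_y}.
\]
By H\"older's inequality,
\[
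\|S\|_{L^1}\le C\lambda^{1/2}\|\zeta U\|_{L^2(\R^n)},\qquad
\|S\|_{L^{6/5}(|x'|>L\lambda/2)}\le C\exp(-L/C)\|\zeta U\|_{L^2(\R^n)} .
\]
Let $|x|>L\lambda$. The region $|x'|\le L\lambda/2$ contributes at most $C|x|^{-2}\|S\|_{L^1}$ to the integral.
For the rest we use the Hardy--Littlewood--Sobolev inequality from $L^{6/5}(\R^3)$ to $L^2(\R^3)$. Integrating in time, we arrive at
\[
\|f_2\mathbf 1_{\{|x-h|>L\lambda\}}\|_{L^2}\le CL^{-1/2}.
\]
By the Sobolev inequality, $\|f_1\mathbf 1_{\{|x|<\gamma\}}\|_{L^2}\le C\gamma^{3/n}$. Together with \eqref{eq:transverse}, this shows
\begin{equation}\label{eq:neck}
\lim_{L\to\infty,\ \gamma\downarrow0}\ \limsup_{\eps\downarrow0}\|U\mathbf 1_{\{|x-h|>L\lambda,\ |x|<\gamma\}}\|_{L^2}=0 .
\end{equation}

On $\{|x|\ge\gamma\}$, Lemma~\ref{lem:far}~a) applies because $r/\ell\to\infty$. As $\tau^2\ge r_0$, both $|U|-|f|$ and $(\p_t-\Delta)f$
tend to zero uniformly there. So $f$ converges locally uniformly on $\{x\ne0\}$ to a caloric function $f^\infty$.
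Since $f_2\to0$ in $L^2$ on $\{|x|\ge\gamma\}$, the function $f^\infty$ is the weak limit of $f_1$ and lies in $L^2_tH^1_{\rm loc}$.
The plane $\{x=0\}$ has codimension three and hence zero $H^1$ capacity. Therefore $f^\infty$ is caloric across this plane, and
$|f^\infty|\le C$ on $B_2\times(-1,0)$.

\smallskip
\emph{Step 7: Conclusion.}
In the rescaled variables, $|z_1|\le1$. We combine \eqref{eq:core}, the strong convergence of $J$, \eqref{eq:neck}, and the bounds for
$J^\infty$ and $f^\infty$:
\[
\limsup\int_{-\vartheta^2}^0\int_{B_{2\vartheta}(z_1)}|U|^2\le C\vartheta^{k+2}+C\vartheta^{n+2}.
\]
By \eqref{eq:local}, $\limsup\int_{B_\vartheta(z_1)}|U(\cdot,0)|^2\le C\vartheta^k$. This is the estimate left open in Step~1.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Part i) is Lemma~\ref{lem:data}. For ii), we first show that \eqref{H} improves itself. Fix $\vartheta\in(0,\frac14)$ with
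$C_0+1\le\vartheta^{-\sigma}$. By Theorem~\ref{thm:stab}, $X(r_0)\le C\eps r_0^{-k}\le r_0$. Iterating Proposition~\ref{prop:decay} gives
\[
X(r)\le C(r_0/r)^\sigma r_0\le C\eps^{(2n-1)\sigma}\qquad\text{for }r_1\le r\le r_0 .
\]
For $\eps^{1+\sigma}\le r\le r_1$, we deduce
\[
X(r)\le(r_1/r)^kX(r_1)\le C|\log\eps|^{3k}\eps^{(n+2)\sigma}.
\]
For $r\le\eps^{1+\sigma}$, Lemma~\ref{lem:micro}~a) gives $X(r)\le C(r/\eps)^3\le C\eps^{3\sigma}$.
So for all $\eps$ below a threshold which does not depend on $T_*$, hypothesis \eqref{H} implies $X(r)\le\frac12\eps^\sigma$ for all $r\le r_0$.

At $t=0$, the quantity $\sup_{z,\,r\le r_0}r^{-k}\int_{B_r(z)}q$ is $O(\eps)$ by \eqref{P3}. It is continuous in $t$ while the solution is smooth.
Hence the set of all $T_*\in[0,T]$ such that the solution is smooth on $[0,T_*]$ and satisfies \eqref{H} is nonempty and open.
It is closed by Lemma~\ref{lem:micro}~a) and (F1). So it contains $T$. The remaining assertions follow from
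Theorem~\ref{thm:stab} and Lemma~\ref{lem:micro}. \qed

\subsection{Proof of the Corollary}
Let $M=\R^n/10\,\mathbb Z^n$, let $\Sigma_0=\{|z|=1,\ z_{n-1}=z_n=0\}$, and let $\phi_0(z)=z_1$, the first coordinate.
The map $(|z|^2-1,z_{n-1},z_n)$ can be modified outside $B_2$ so that it is periodic and its first component stays positive there.
Hence Theorem~\ref{thm:main}~i) applies with the trivial bundle.

The graph of $\phi_0$ is an ellipsoid with semi-axes $\sqrt2,1,\dots,1$ in the $(k+1)$-plane $\{\theta=z_1,\ z_{n-1}=z_n=0\}$.
Under MCF it stays in this plane and remains smooth and convex until it shrinks to a point \cite{GH,Hui}.
It encloses the unit sphere of the plane and differs from it. So by the strong maximum principle it survives until some time $T>1/(2k)$.
The plane projects injectively to $\R^n$. Thus (A) holds on $[0,T]$, and Theorem~\ref{thm:main} provides the solutions.

The limit measures are supported in $\overline{B_1}$ and do not vanish at time $T$. But a $k$-dimensional Brakke flow in $\R^n$ which starts in
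$\overline{B_1}$ is supported in $\{|z|^2\le1-2kt\}$, see \cite[Chapter~3]{Bra}. This follows by testing Brakke's inequality with
$(|z|^2+2kt-1)_+^4$ and does not require integrality. Such a flow therefore vanishes at time $T$. \qed

\section{Stability of the Yang--Mills--Higgs flow near a smooth evolution}\label{sec:stab}
We now prove Theorem~\ref{thm:stab}. In this section $\bar\xi$, $\Pi$, $N$ and $u$ are again the variable objects of Section~\ref{sec:results}.
We construct $B$, and then estimate the relative energy and the charge in turn.

\subsection{The velocity field}
On $\mathcal C_t$, let $H\in N$ be the mean curvature vector of the leaves, and put $H':=\p_{e_4}H$. For $p\in\mathcal C_t$ and small
$x\in T^\perp\Sigma_t$, define
\[
B(p+x):=H(p)+(H'\cdot e_4)\,x-(H'\cdot x)\,e_4 ,
\]
and extend $B$ by means of a cutoff. Write $B_{\alpha\beta}:=\p_\alpha B\cdot e_\beta$ and $\mathcal L:=\p_t+L_B$, where $L_B$ is the Lie derivative.
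We claim that
\begin{align}
\label{eq:B1}
B_{ij}+B_{ji}&=2(H'\cdot e_4)\,\delta_{ij}&&\text{on }\mathcal C_t,\\
\label{eq:B2}
d\xi&=-B^\flat\wedge\bar\xi&&\text{on }\mathcal C_t,\\
\label{eq:B3}
\mathcal L\xi&=B_{aa}\,\bar\xi+(B_{ai}+B_{ia})\,e^i\wedge\iota_a\bar\xi&&\text{on }\mathcal C_t,\\
\label{eq:B4}
\la\mathcal L\xi,\bar\xi\ra&=B_{aa}+O(s^2)&&\text{on }\{s<\rho\}.
\end{align}
Condition \eqref{eq:B1} is automatic in codimension one. It is needed here because the trace-free part of $(\sT_{ij})$ is only linear in $F^-$.

\begin{proof}[Proof of \eqref{eq:B1}--\eqref{eq:B4}]
Identity \eqref{eq:B1} is read off from the definition of $B$.

The distribution $N$ is the preimage under $\pi$ of the line field $\R e_4$ on $\mathcal C_t$, so it is integrable. By Frobenius' theorem,
$d\bar\xi=b\wedge\bar\xi$ for a one-form $b$. On $\mathcal C_t$, Cartan's formula gives
$b(e_i)=-\sum_a[e_i,e_a]\cdot e_a=-H\cdot e_i$. As $d\eta=0$ there, \eqref{eq:B2} follows.

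We have $\mathcal L\bar\xi=(\p_t+\p_B)\bar\xi+B_{\alpha\beta}\,e^\alpha\wedge\iota_\beta\bar\xi$. Since $|\bar\xi|=1$, this gives
$\la\mathcal L\bar\xi,\bar\xi\ra=B_{aa}$ in the whole tube. By (A), the flow of $B$ carries leaves to leaves. Hence
$(\p_t+\p_B)\bar\xi=B_{ai}\,e^i\wedge\iota_a\bar\xi$ on $\mathcal C_t$. Finally, $\p_t+\p_B$ is tangent to the space-time track of $\mathcal C_t$,
on which $1-\eta$ vanishes to second order. So $\mathcal L\eta=O(s^2)$, and \eqref{eq:B3} and \eqref{eq:B4} follow.
\end{proof}

\subsection{Quantitative stability of the relative energy}

\begin{proof}[Proof of \eqref{eq:stab}]
Put $W:=V+\iota_B\F$. By \eqref{eq:cons}, $\int\sT:\nabla B=\eps\int\la V,\iota_B\F\ra$. Therefore
\[
\frac d{dt}\int e=-\eps\int|V|^2=-\eps\int\la V,W\ra+\int\sT:\nabla B .
\]
Also by \eqref{eq:cons}, $\mathcal L\omega=\eps\,d\la W\wedge\F\ra$. Integrating by parts, we get
\[
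\frac d{dt}\int\omega\wedge\xi=\eps\int\la W\wedge\F\ra\wedge d\xi+\int\omega\wedge\mathcal L\xi .
\]
In the tube, every vector $\mathbf w$ and every $\mathcal V$-valued one-form $b$ satisfy
\begin{equation}\label{eq:algebra}
\mathbf w^\flat\wedge\la b\wedge\F\ra\wedge\bar\xi=\la b,\iota_{\mathbf w}(F^+-F^-)\ra .
\end{equation}
With \eqref{eq:B2} and \eqref{eq:coercive}, this gives
\[
\eps\la W\wedge\F\ra\wedge d\xi=\eps\la W,\iota_B\F\ra+O\big(\sqrt{\eps q}\,|W|\big).
\]
The same relation holds outside the tube, where $q=e$. Subtracting the two time derivatives and using Young's inequality, we find
\[
\frac d{dt}\E+\frac\eps2\int|W|^2\le C\E+\int\mathcal R,\qquad\mathcal R:=\sT:\nabla B-\omega\wedge\mathcal L\xi .
\]
It remains to show that $|\mathcal R|\le Cq$. This is clear for $s\ge\rho/2$. In the tube, $\mathcal R/\eps$ is a quadratic form in $\F$
with smooth coefficients. We examine its blocks with respect to $\F=F^++u$.

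If $u=0$, then $\sT$ is $e$ times the projection onto $\Pi$, and $\omega=e\,e^{1234}$. So
$\mathcal R=e\,(B_{aa}-\la\mathcal L\xi,\bar\xi\ra)=O(s^2e)$ by \eqref{eq:B4}.

At a point of $\mathcal C_t$ and for arbitrary $\F$, we have up to errors $O(\eps|u|^2)$
\[
\sT_{ab}=e\,\delta_{ab},\qquad\sum_i\sT_{ii}=0,\qquad\sT_{ai}=-\eps\la\iota_a\F,\iota_iF^+\ra,\qquad\omega\wedge\bar\xi=e .
\]
Contracting the trivial identity $\omega\wedge e^i\wedge\bar\xi=0$ with $e_a$ and using \eqref{eq:algebra}, we also get
\[
\omega\wedge e^i\wedge\iota_a\bar\xi=-e^i\wedge\iota_a\omega\wedge\bar\xi
=-\eps\la\iota_a\F,\iota_i(F^+-F^-)\ra=\sT_{ai}+O(\eps|u|^2).
\]
Now \eqref{eq:B1} and \eqref{eq:B3} show that $\mathcal R=O(\eps|u|^2)$ on $\mathcal C_t$. So the block of $\mathcal R/\eps$ which couples $F^+$ with $u$
vanishes on $\mathcal C_t$, and it is $O(s)$ in the tube. Altogether,
\[
|\mathcal R|\le C\eps\big(s^2|F^+|^2+s|F^+||u|+|u|^2\big)\le Cq .\qedhere
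\]
\end{proof}

\subsection{Quantitative stability of the charge}
Let $\gamma_t\colon\Sigma_0\to\Sigma_t$ be a smooth family of diffeomorphisms with $\gamma_0=\mathrm{id}$. We claim that
\begin{equation}\label{eq:charge}
\int_{\Sigma_0}|m(\gamma_t(p),t)-m(p,0)|\,d\mathcal H^k(p)\le C\int_0^t\Big(\E+\eps\int_M|W|^2\Big)dt' .
\end{equation}

\begin{proof}[Proof of \eqref{eq:charge}]
By \eqref{eq:cons}, $dZ=0$ and $\p_tZ=d\Xi$ with $|\Xi|\le C\eps|V||\F|$. The discs $D_{\gamma_t(p)}$ move rigidly, with a bounded velocity
$\mathbf w$ along which $\chi$ is constant. By Cartan's formula and Stokes' theorem,
\[
\frac d{dt}m(\gamma_t(p),t)=-\int_{D_{\gamma_t(p)}}d\chi\wedge(\Xi+\iota_{\mathbf w}Z).
\]
On the support of $d\chi$ we have $e\le Cq$, so the integrand is bounded by $C(q+\eps|W|^2)$. We integrate in $p$ and $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stab}}
Inequality \eqref{eq:stab} was proved above. Gronwall's lemma and \eqref{eq:charge} give
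\[
\E(t)+\|m(\cdot,t)-4\pi\|_{L^1(\Sigma_t)}\le C\delta .
\]
On the disc $D_p$, \eqref{eq:Z} and \eqref{eq:coercive} yield $v(p)Z=e\,e^{123}(p)+O(\sqrt{eq})$.
The Jacobian of the normal coordinates is $1+O(s)$, and $\psi$ and $\beta$ differ by $O(s)$ from their values at $p$.
Moreover, $se+(1-\chi)e\le C\sqrt{eq}$. Integrating first over the discs, we obtain
\[
\Big|\int_M\psi\,e-\int_{\Sigma_t}\psi\,v\,m\,d\mathcal H^k\Big|+\Big|\int_MZ\wedge\beta-\int_{\Sigma_t}m\,\beta\Big|
\le C\Big(\delta\int_Me\Big)^{1/2}.
\]
The choice $\psi=1$ shows that $\int_Me\le C$. Replacing $m$ by $4\pi$ costs at most $C\delta$, which completes the proof. \qed

\end{document}
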